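\documentclass{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\title{Two-variable Green functions as traces of Frobenius}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newcommand\bB{{\mathbf B}}
\newcommand\bG{{\mathbf G}}
\newcommand\bH{{\mathbf H}}
\newcommand\bL{{\mathbf L}}
\newcommand\bM{{\mathbf M}}
\newcommand\bO{{\mathbf O}}
\newcommand\bP{{\mathbf P}}
\newcommand\bT{{\mathbf T}}
\newcommand\bU{{\mathbf U}}
\newcommand\bX{{\mathbf X}}
\newcommand\bY{{\mathbf Y}}
\newcommand\bZ{{\mathbf Z}}
\newcommand\CE{{\mathcal E}}
\newcommand\CH{{\mathcal H}}
\newcommand\CI{{\mathcal I}}
\newcommand\CL{{\mathcal L}}
\newcommand\CP{{\mathcal P}}
\newcommand\CS{{\mathcal S}}
\newcommand\CY{{\mathcal Y}}
\newcommand\fh{{\mathfrak h}}
\newcommand\Ql{{\overline{\mathbb Q}_\ell}}
\newcommand\GF{{\bG^F}}
\newcommand\LF{{\bL^F}}
\newcommand\tQ{{\tilde Q}_\bL^\bG}
\newcommand\inv{^{-1}}
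\newcommand\lexp[2]{{}^{#1}#2}
\DeclareMathOperator\Ad{Ad}
\DeclareMathOperator\ad{ad}
\DeclareMathOperator\IC{IC}
\DeclareMathOperator\Ind{Ind}
\DeclareMathOperator\ind{ind}
\DeclareMathOperator\Lie{Lie}
\DeclareMathOperator\pr{pr}
\DeclareMathOperator\Trace{Trace}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\begin{document}
\begin{abstract}
We express two-variable Green functions as traces of Frobenius on generalised
Springer fibres. Nothing is assumed about $p$, $q$ or the centre, and the
formula holds on any coset of a disconnected reductive group. It follows that
the formulae of Digne-Michel (2021) are unconditional. We also deduce the
Mackey formula on a coset, and the conjectures of Malle and Rotilio, except for
some cases of integrality in characteristics $2$ and $3$.
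\end{abstract}
\maketitle

Consider a linear algebraic group $\tilde\bG$ over $\overline{\mathbb F}_p$
whose identity component $\bG$ is reductive, and an endomorphism $F$ of
$\tilde\bG$ which is a Frobenius root: for some $\delta$, the map $F^\delta$ is
the Frobenius endomorphism for a field with $q^\delta$ elements. We fix an
$F$-stable component $\bG^1$ of $\tilde\bG$ and a parabolic subgroup
$\bP=\bL\ltimes\bU$ of $\bG$ whose Levi subgroup $\bL$ is $F$-stable. We assume
that the set $\bL^1$ of elements of $\bG^1$ which normalise $\bL$ and $\bP$ is
non-empty and $F$-stable; it is a coset of $\bL$. The connected case is
$\bG^1=\bG$, where $\bL^1=\bL$.

A pair $(g,l)\in\bG^{1F}\times\bL^{1F}$ acts on $\bG/\bU$ by
$x\bU\mapsto gxl\inv\bU$. We shall compare the Deligne-Lusztig variety with the
variety of fixed points of this pair:
$$\bX_\bU=\{x\bU\mid x\bU\cap F(x\bU)\ne\emptyset\},\qquad
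\bY_{g,l}=\{x\bU\mid x\inv gx\in l\bU\}.$$
Traces on graded spaces will always be alternating sums. The integer
$\Lambda_\bL^\bG(g,l)=\Trace((g,l)\mid H^*_c(\bX_\bU))$ is the kernel of
Lusztig induction and restriction:
$$R_\bL^\bG(f)(g)=\frac1{|\LF|}\sum_{l\in\bL^{1F}}\Lambda_\bL^\bG(g,l)f(l),
\qquad
\lexp*R_\bL^\bG(\varphi)(l)=\frac1{|\GF|}\sum_{g\in\bG^{1F}}
\Lambda_\bL^\bG(g,l)\varphi(g).$$
We leave the cosets out of the notation, and we apply these formulae to
arbitrary functions. The two-variable Green function is
$Q_\bL^\bG(u,v)=|\LF|\inv\Lambda_\bL^\bG(u,v)$ for $u$ and $v$ unipotent (some
authors replace $v$ by $v\inv$).

In the connected case, Digne and Michel \cite{DM} gave two formulae for
$Q_\bL^\bG$ and applied them to the conjectures of \cite{MR}. They assume that
$q$ is large or that the centre of $\bG$ is connected, because they use the
comparison between Lusztig induction and induction of character sheaves, proved
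under these assumptions in \cite{GF} and \cite{Sh} respectively. The following
formula needs no assumption. Note that $F$ does not in general act on the
variety $\bY_{g,l}$.

\begin{theorem}\label{main}
Let $g\in\bG^{1F}$ and $l\in\bL^{1F}$. Up to canonical isomorphism,
$H^*_c(\bY_{g,l})$ depends on $\bL^1$ but not on $\bU$. It carries an action of
$F$, also independent of $\bU$, whose $n$-th power is the natural action of
$F^n$ whenever $F^n$ stabilises $\bU$. We have
$$\Trace((g,l)\mid H^*_c(\bX_\bU))=\Trace(F\mid H^*_c(\bY_{g,l})).$$
\end{theorem}

We deduce that the theorem of \cite{GF} and the formulae of \cite{DM} hold for
all $q$. We then prove the conjectures of \cite{MR} on the support of
$Q_\bL^\bG$, on regular elements and on groups of type $A$. We prove their
integrality conjecture when $p\ge5$ or $p$ is good for $\bL$; in the remaining
cases we only bound the denominator by a power of $p$. In the last section we
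prove the Mackey formula on an arbitrary coset.

The closest earlier work is \cite{GRV}. For a connected group with a Frobenius
endomorphism, Gaitsgory, Rozenblyum and Varshavsky use categorical traces to
compare the two inductions for all $q$, and they show that $R_\bL^\bG$ does not
depend on $\bP$. In that case Theorem \ref{main} should be seen as a variant of
their result. Our proof is independent of theirs, and we have not compared the
two constructions of the action of $F$. Ours comes from the regular locus, like
the one which defines generalised Green functions; in that form the comparison
for all $q$ is described as open in \cite{Ge}. The proof of Theorem \ref{main}
uses neither the classification nor the cleanness of cuspidal character
sheaves, which is why it applies to cosets.

We shall need the character formula in the following form.
\begin{proposition}(See \cite[Proposition 2.6]{DM94} and its proof)\label{char}
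Let $g=su$ and $l=tv$ be the Jordan decompositions in $\tilde\bG$, and let
$\bH=C_\bG(s)^0$. Then
$$\Lambda_\bL^\bG(g,l)=|\bH^F|\inv\sum_{\{x\in\GF\mid\lexp xt=s\}}
\Lambda^\bH_{\bH\cap\lexp x\bL}(u,\lexp xv),$$
where the term indexed by $x$ is computed with $\bH\cap\lexp x\bU$, and is $0$
if $\lexp xv\notin\bH u$.
\end{proposition}

We say that $l\in\bL^1$ is \emph{$\bG$-regular} if $1$ is not an eigenvalue of
$\Ad l$ on $\Lie\bG/\Lie\bL$. This means that the connected centraliser in
$\bG$ of the semisimple part of $l$ lies in $\bL$. In that case the groups
$\bH\cap\lexp x\bU$ are trivial, so
\begin{equation}\label{regular}
\Lambda_\bL^\bG(g,l)=|\{x\in\GF\mid\lexp xl=g\}|
\qquad\text{if $l$ is $\bG$-regular.}
\end{equation}

\section*{A trace formula for two-variable Green functions}
Sheaves have coefficients in $\Ql$ and direct images are derived. A Weil
complex is a bounded constructible complex $K$ with an isomorphism
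$F^*K\simeq K$; we write $\chi_K$ for its characteristic function.

Grothendieck's formula $\Trace(F\mid H^*_c(V,K))=\sum_{x\in V^F}\chi_K(x)$
holds for any Frobenius root $F$ of a quasi-projective variety $V$. Indeed, let
$\overline V$ be a compactification defined over $\mathbb F_{q^\delta}$ and
embed $V$ in $\overline V^\delta$ by $x\mapsto(x,Fx,\dots,F^{\delta-1}x)$. Then
$F$ extends to the map
$(x_1,\dots,x_\delta)\mapsto(x_2,\dots,x_\delta,F^\delta x_1)$. This map has
finitely many fixed points, with nilpotent differential at each of them. By the
main result of \cite{Va}, the Lefschetz-Verdier local term at a fixed point
where the differential has no eigenvalue $1$ is the trace on the stalk. We
apply this to the extension of $K$ by zero.

We now construct the action of $F$. Let $\bZ=C_\bL(\bL^1)^0$, an $F$-stable
central torus of $\bL$. Take a cocharacter of $Z(\bL)^0$ with positive weights
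on $\Lie\bU$. Its orbit under $\bL^1$ is finite, and the sum of this orbit is a
cocharacter of $\bZ$ with the same property. Hence $C_\bG(\bZ)=\bL$.

Fix $l\in\bL^{1F}$ and let $\Sigma$ be the closure of its $\bL$-class; it is a
finite union of $\bL$-classes (see \cite{Sp}). Let $\bZ'$ be the set of
$z\in\bZ$ such that $zl$ is $\bG$-regular. It is $F$-stable, and its complement
is a finite union of fibres of non-trivial characters of $\bZ$. It does not
change if $l$ is replaced by another element of $\Sigma$, since the
characteristic polynomial of $\Ad(zm)$ on $\Lie\bG/\Lie\bL$ is the same for all
$m\in\Sigma$. We denote by $j$ the inclusion $\bZ'\to\bZ$ and its base changes.
Let $J=j_*\Ql$, let $\fh$ be the cohomology algebra of the stalk $J_1$, and let
$c=\Trace(F\mid\fh)$.

\begin{lemma}\label{c}
We have $\fh^0=\Ql$, the eigenvalues of $F$ on $\fh$ are algebraic integers,
and $c\ne0$.
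\end{lemma}
\begin{proof}
The first assertion holds because $\bZ$ is normal. The components of $\bZ-\bZ'$
are translates of subtori, so their non-empty reduced intersections $\bZ_I$ are
smooth, of pure codimension $d_I\ge1$. Resolve $j_!\Ql$ by the constant sheaves
on $\bZ$ and on the $\bZ_I$, and dualise. This shows that $J$ is an iterated
extension of one copy of the constant sheaf on $\bZ$ and of shifts of the
sheaves $\Ql(-d_I)$ on the $\bZ_I$, compatibly with a power of $F$. Thus each
eigenvalue of $F$ on $\fh^{>0}$ is a root of unity times some $q^{d_I}$. So
$c\equiv1$ modulo any prime above $p$.
\end{proof}

Consider the varieties
\begin{align*}
\bO_\bU&=\{(g,z,x\bP)\in\bG^1\times\bZ\times\bG/\bP\mid
x\inv gx\in z\Sigma\bU\},\\
\bO&=\{(g,z,x\bL)\in\bG^1\times\bZ'\times\bG/\bL\mid x\inv gx\in z\Sigma\}.
\end{align*}
Both map to the quotient stack $[\Sigma/\bL]$. Let $A$ be an $\bL$-equivariant
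complex on $\Sigma$, that is, a complex on this stack. Pulling it back and
taking direct images with compact support, we get complexes $K_\bU(A)$ on
$\bG^1\times\bZ$ and $K(A)$ on $\bG^1\times\bZ'$. The restriction of $K_\bU(A)$
to $z=1$ is the parabolic induction of $A$, without shift; we denote it by
$\ind_\bP A$.

Let $\bL^1_{\rm reg}$ be the set of $\bG$-regular elements. The map
$(y,m)\mapsto ymy\inv$ from $\bU\times\bL^1_{\rm reg}$ to $\bL^1_{\rm reg}\bU$
is \'etale and bijective, hence an isomorphism. So $x\bL\mapsto x\bP$
identifies $\bO$ with the part of $\bO_\bU$ above $\bZ'$, and
$j^*K_\bU(A)=K(A)$.

\begin{lemma}\label{acyclic}
The adjunction morphism $K_\bU(A)\otimes\pr_\bZ^*J\to j_*K(A)$ is an
isomorphism.
\end{lemma}
\begin{proof}
Above an open subset $V$ of $\bG/\bP$ on which $\bG\to\bG/\bP$ has a section,
$\bO_\bU$ is the product $V\times\Sigma\times\bU\times\bZ$, and the pull-back
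$A'$ of $A$ comes from the factor $\Sigma$. The K\"unneth formula for direct
images over a field (see \cite[Th.\ finitude, 1.9]{SGA}) gives
$A'\otimes\pr_\bZ^*J\simeq j_*j^*A'$. Since $\bO_\bU\to\bG^1\times\bZ$ is
proper, we conclude by the projection formula.
\end{proof}

Assume now that $A$ is a Weil complex. Since $F$ acts on $\bO$, the restriction
$N(A)$ of $j_*K(A)$ to $z=1$ is a Weil complex on $\bG^1$. For $g\in\bG^{1F}$,
the space $H^*(N(A)_g)$ is a graded $\fh$-module with a compatible action of
$F$, and none of this involves $\bU$. By Lemma \ref{acyclic} this module is
$H^*((\ind_\bP A)_g)\otimes\fh$. Hence
$$H^*((\ind_\bP A)_g)=H^*(N(A)_g)/\fh^{>0}H^*(N(A)_g).$$
This defines an action of $F$ on the left-hand side, and shows that this space
and this action are independent of $\bU$. If $F^n$ stabilises $\bU$, the
isomorphism of Lemma \ref{acyclic} commutes with $F^n$, so the $n$-th power of
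our action is the natural one. Filtering by the submodules
$\fh^{\ge i}H^*(N(A)_g)$, we get
\begin{equation}\label{chiN}
\chi_{N(A)}(g)=c\,\Trace(F\mid H^*((\ind_\bP A)_g)).
\end{equation}

\begin{theorem}\label{sheaves}
For any $\bL$-equivariant Weil complex $A$ on $\Sigma$ and any $g\in\bG^{1F}$
we have $\Trace(F\mid H^*((\ind_\bP A)_g))=R_\bL^\bG(\chi_A)(g)$.
\end{theorem}

Let $A_l$ be the direct image with compact support of $\Ql$ by the map
$\bL\to\Sigma$, $m\mapsto\lexp ml$. Then $K_\bU(A_l)$ is the direct image with
compact support of the constant sheaf on
$\{(g,z,x\bU)\mid x\inv gx\in zl\bU\}$, and $K(A_l)$ is that of the constant
sheaf on $\bG\times\bZ'$ by $(x,z)\mapsto(\lexp x(zl),z)$. The function
$\chi_{A_l}$ is $|C_\bL(l)^F|$ times the characteristic function of the
$\LF$-class of $l$. So Theorem \ref{main} is the case $A=A_l$ of Theorem
\ref{sheaves}. By \eqref{chiN} and Lemma \ref{c}, it amounts to
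\begin{equation}\label{goal}
\chi_{N(A_l)}(g)=c\,\Lambda_\bL^\bG(g,l).
\end{equation}

Conversely, these cases imply Theorem \ref{sheaves}. Indeed, its left-hand side
and $\chi_A$ are both additive in $A$, so they are determined by their values
on simple equivariant Weil sheaves. Both vanish when $F$ permutes non-trivially
the isotypic components of such a sheaf. The other simple objects are the
$F$-stable irreducible equivariant local systems on classes, extended by zero.
Their Weil structure is unique up to a scalar, and by Lang's theorem their
characteristic functions form a basis of the $\LF$-invariant functions on
$\Sigma^F$. So the left-hand side is a linear function of $\chi_A$, and the
$\chi_{A_m}$ for $m\in\Sigma^F$ span the invariant functions.

To prove \eqref{goal}, we pair each side with a test function and view the
result as the value at $1$ of a function on $\bZ^F$. The two functions will
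agree on $\bZ'^F$ and involve few characters of $\bZ^F$.

Let $\bT$ be an $F$-stable maximal torus of $\bG$, let $\theta$ be a character
of $\bT^F$, and let $\CL_\theta$ be the Kummer local system on $\bT$ with
characteristic function $\theta$. Let $\Omega(\bT,\theta)$ be the set of
isomorphism classes of the local systems $\omega^*\CL_\theta$, where $\omega$
runs over the homomorphisms $\bZ\to\bT$ induced by inner automorphisms of
$\bG$. There are at most $|W|$ such homomorphisms, where $W$ is the Weyl group
of $\bG$. Let $\Theta(\bT,\theta)$ be the set of characters of $\bZ^F$ which
correspond to the $F$-stable elements of $\Omega(\bT,\theta)$.

We say that a function on $\bG^{1F}$ has \emph{type} $(\bT,\theta)$ if all
constituents of the $\GF$-module spanned by its right translates lie in the
geometric Lusztig series of $(\bT,\theta)$. Every function is a sum of
functions which have a type. If $f$ on $\bL^{1F}$ has type $(\bT',\theta')$,
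then $f(mz)=\theta'(z)f(m)$ for $z\in Z(\bL)^{0F}$.

\begin{lemma}\label{types}
The map $R_\bL^\bG$ preserves types. If $\varphi$ has type $(\bT,\theta)$, then
$\lexp*R_\bL^\bG(\varphi)$ is a sum of functions whose types are geometrically
conjugate in $\bG$ to $(\bT,\theta)$. In particular
$z\mapsto\lexp*R_\bL^\bG(\varphi)(zl)$ is in the span of $\Theta(\bT,\theta)$.
\end{lemma}
\begin{proof}
Under right translation by $\GF\times\LF$, the function $\Lambda_\bL^\bG$
generates a module whose constituents $\rho\otimes\overline\psi$ occur in the
groups $H^i_c(\bX_\bU)$. Suppose that $\psi$ occurs in $R_{\bT'}^\bL(\theta')$.
By the transitivity of Deligne-Lusztig varieties and the K\"unneth formula,
$\rho$ occurs in one of the cohomology groups which define
$R_{\bT'}^\bG(\theta')$. So $\rho$ is in the geometric series of
$(\bT',\theta')$, by \cite[Theorem 6.2]{DL} (see \cite[\S11]{DL} for Frobenius
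roots). The first two assertions follow by orthogonality of matrix
coefficients. Finally, two pairs are geometrically conjugate exactly when their
local systems are conjugate, so the characters $\theta'|_{\bZ^F}$ which appear
are in $\Theta(\bT,\theta)$.
\end{proof}

The next lemma plays the same role for the other side of \eqref{goal}. Its
proof is modelled on that of \cite[Theorem 6.2]{DL}. We fix a Borel subgroup
$\bB_0=\bT\ltimes\bU_0$ of $\bG$.

\begin{lemma}\label{monodromy}
Let $V$ be a variety with morphisms $b\colon V\to\bG/\bU$,
$b'\colon V\to\bG^1/\bU$, $e\colon V\to\bG/\bU_0$ and
$e'\colon V\to\bG^1/\bU_0$. Let
$$E=\{(\xi,g,z,t)\in V\times\bG^1\times\bZ\times\bT\mid
gb(\xi)=b'(\xi)z,\ ge(\xi)=e'(\xi)t\},$$
with projections $\pr_\bZ$ and $\pr_\bT$. Then the cohomology sheaves of
$\pr_{\bZ!}\pr_\bT^*\CL_\theta$ are local systems with composition factors in
$\Omega(\bT,\theta)$.
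\end{lemma}
\begin{proof}
Such local systems are stable under kernels, cokernels and extensions, so we
may replace $V$ by the pieces of a stratification. We may thus assume that
$b=\beta\bU$ for a morphism $\beta\colon V\to\bG$.

Choose a Borel subgroup $\bT_1\ltimes\bU_1$ of $\bP$ with $\bT_1\subset\bL$, so
that $\bU_1=\bU\rtimes(\bU_1\cap\bL)$. We may assume that the image of
$\beta\inv e$ in $\bG/\bB_0$ lies in one Bruhat cell $\bU_1n\bB_0/\bB_0$, where
$n\inv\bT_1n=\bT$. The map from $\bU_1$ to this cell has a section. So, after
multiplying $\beta$ on the right by a morphism $V\to\bU$, we have
$\beta(\xi)\inv e(\xi)\in\bL n\bB_0/\bU_0$ for all $\xi$.

Put $\omega(z)=n\inv zn$ and $\kappa=\beta(\xi)z\beta(\xi)\inv$. As $z$ is
central in $\bL$, we have $\kappa b(\xi)=b(\xi)z$ and
$\kappa e(\xi)=e(\xi)\omega(z)$. Hence
$$(\xi,g,z,t)\mapsto((\xi,g\kappa\inv,1,t\omega(z)\inv),z)$$
is an isomorphism $E\simeq E_1\times\bZ$, where $E_1=\pr_\bZ\inv(1)$. Since
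$\CL_\theta$ is multiplicative, $\pr_\bT^*\CL_\theta$ becomes the external
product of its restriction to $E_1$ with $\omega^*\CL_\theta$. The lemma
follows from the K\"unneth formula.
\end{proof}

A non-zero function on a finite abelian group $\Gamma$ which is a combination
of at most $d$ characters is non-zero at $|\Gamma|/d$ points at least. Indeed,
its translates span a space of dimension at most $d$, so the supports of at
most $d$ of them cover $\Gamma$. This leads us to the condition
\begin{equation}\label{large}
|\Theta(\bT,\theta)|\cdot|\bZ^F-\bZ'^F|<|\bZ^F|\quad
\text{for all }(\bT,\theta).
\end{equation}
When it holds, a function in the span of $\Theta(\bT,\theta)$ is determined by
its restriction to $\bZ'^F$.

\begin{lemma}\label{large case}
Condition \eqref{large} implies \eqref{goal}.
\end{lemma}
\begin{proof}
Consider the functions $\varphi(g)=R_\bT^\bG(\theta)(ag)$, where
$a\inv\in\bG^{1F}$. They span all functions on $\bG^{1F}$, since the regular
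character of $\GF$ is a combination of Deligne-Lusztig characters
\cite[7.5]{DL}. It is thus enough to prove \eqref{goal} after summing against
one of them.

We first write $\varphi$ in terms of sheaves, using a cyclic shift as in
\cite[3.1]{Lgen}. Choose $n$ such that $F^n$ is a Frobenius endomorphism which
stabilises $\bU_0$, and let $m$ be a positive multiple of $n$. Let $V_m$ be the
variety of sequences $(e_0,\dots,e_m)$ with $e_i\in\bG/F^i(\bU_0)$ and
$e_i\cap e_{i+1}\ne\emptyset$. Let
$$E_m=\{(e_\bullet,g,t)\in V_m\times\bG^1\times\bT\mid age_0=e_mt\}.$$
The formula
$$\Phi(e_\bullet,g,t)=
\bigl((F((ag)\inv e_{m-1}t),Fe_0,\dots,Fe_{m-1}),Fg,Ft\bigr)$$
defines a universal homeomorphism of $E_m$ lying over the map $F$ of
$\bG^1\times\bT$. So $B_m=\pr_{\bG^1!}\pr_\bT^*\CL_\theta$ is a Weil complex on
$\bG^1$.

On the fibre over an $F$-fixed point $(g,t)$, the map $\Phi^m$ sends $e_i$ to
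$(ag)\inv F^m(e_i)t$, so $\Phi$ is a Frobenius root of this fibre. Its fixed
points correspond to the $e_0\in\bX_{\bU_0}$ such that $F^me_0=age_0t\inv$.
Hence
$$\chi_{B_m}(g)=\sum_{t\in\bT^F}\theta(t)
\Trace(F^m(ag,t)\inv\mid H^*_c(\bX_{\bU_0})).$$
Since $F^n$ is invertible on $H^*_c(\bX_{\bU_0})$, the identity is a linear
combination of its positive powers. An automorphism of finite order has the
same Lefschetz number as its inverse. Therefore $\varphi$ is a linear
combination of the $\chi_{B_m}$.

Now let $M=\pr_{\bZ!}(\pr_{\bG^1}^*B_m\otimes K_\bU(A_l))$. We apply Lemma
\ref{monodromy} with $V=V_m\times\bG/\bU$ and
$(b,b',e,e')=(x\bU,xl\bU,e_0,a\inv e_m)$. It shows that the cohomology sheaves
$\CH^i$ of $M$ are local systems with composition factors in
$\Omega(\bT,\theta)$. The complex $j^*M$ is a Weil complex. As $\bZ$ is smooth,
the Weil structure of $j^*\CH^i$ extends to $\CH^i$. Put
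$\tau_m=\sum_i(-1)^i\chi_{\CH^i}$. A simple Weil subquotient of $\CH^i$ either
has zero characteristic function or is an $F$-stable element of
$\Omega(\bT,\theta)$. So $\tau_m$ is in the span of $\Theta(\bT,\theta)$. By
the trace formula,
$$\tau_m(z)=\sum_{x\in\GF}\chi_{B_m}(\lexp x(zl))\qquad\text{for }z\in\bZ'^F.$$

To compute $\tau_m(1)$, consider the Weil complex
$M'=\pr_{\bZ!}(\pr_{\bG^1}^*B_m\otimes j_*K(A_l))$, whose restriction to $\bZ'$
is $j^*M$. By Lemma \ref{acyclic} it is isomorphic to $M\otimes J$. Since the
$\CH^i$ are local systems, the adjunction morphism $M'\to j_*j^*M'$ is an
isomorphism, and it respects the Weil structures. As
$j_*j^*\CH^i=\CH^i\otimes J$, we get
$$c\,\tau_m(1)=\chi_{M'}(1)=\sum_{g\in\bG^{1F}}\chi_{B_m}(g)\chi_{N(A_l)}(g).$$

Taking the linear combination which gives $\varphi$, we obtain $\tau$ in the
span of $\Theta(\bT,\theta)$ such that
$$c\,\tau(1)=\sum_g\varphi(g)\chi_{N(A_l)}(g)\quad\text{and}\quad
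\tau(z)=\sum_{x\in\GF}\varphi(\lexp x(zl))\text{ for }z\in\bZ'^F.$$
The function $\tau'(z)=\sum_g\varphi(g)\Lambda_\bL^\bG(g,zl)$ is in the same
span by Lemma \ref{types}, and it agrees with $\tau$ on $\bZ'^F$ by
\eqref{regular}. So \eqref{large} gives $\tau(1)=\tau'(1)$, as required.
\end{proof}

We remove condition \eqref{large} by restriction of scalars of large prime
degree. This idea comes from \cite{Di} and \cite{Co}; see also \cite{Ge} for
the congruence on Frobenius eigenvalues.

For a prime $r$, equip $\tilde\bG^r$ with the Frobenius root
$F_r(x_1,\dots,x_r)=(Fx_r,Fx_1,\dots,Fx_{r-1})$. We use the coset $(\bG^1)^r$
and the parabolic subgroup $\bL^r\ltimes\bU^r$, and we embed $g$ and $l$
diagonally. The cyclic permutation $\sigma$ of the factors commutes with $F_r$.

\begin{lemma}\label{scalars}
For every large enough prime $r$, condition \eqref{large} holds for
$(\bG^r,F_r)$, and
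$\Lambda_{\bL^r}^{\bG^r}(g,l)\equiv\Lambda_\bL^\bG(g,l)\pmod r$.
\end{lemma}
\begin{proof}
An $F_r$-stable Kummer local system on $\bZ^r$ is determined by its restriction
to the first factor. So the sets $\Theta$ for $\bG^r$ still have at most $|W|$
elements. Projection on a factor identifies the $F_r$-fixed points of $\bZ^r$
and of $\bZ'^r$ with the $F^r$-fixed points of $\bZ$ and of $\bZ'$. We have
$|\bZ^{F^r}|\ge(q^r-1)^{\dim\bZ}$, while the trace formula and Deligne's bounds
give $|(\bZ-\bZ')^{F^r}|=O(q^{r(\dim\bZ-1)})$. This proves the first assertion.

The permutation $\sigma$ acts on $\bX_{\bU^r}$, commutes with $\gamma=(g,l)$,
and has $\bX_\bU$ as variety of fixed points. Assume that $r$ divides neither
$p$ nor the order of $\gamma$. By \cite[Theorem 3.2]{DL}, the Lefschetz number
of $\gamma\sigma$ on $\bX_{\bU^r}$ equals that of $\gamma$ on $\bX_\bU$. The
Lefschetz numbers of $\gamma\sigma$ and $\gamma$ on $\bX_{\bU^r}$ are integers,
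and they are congruent modulo $r$ since $\sigma^r=1$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{sheaves}]
By the K\"unneth formula, the spaces $H^*(N(A_l)_g)$ and $\fh$ for $\bG^r$ are
the $r$-th tensor powers of those for $\bG$. The trace of $F_r$ on such a
tensor power is the trace of $F^r$ on one factor. Lemmas \ref{large case} and
\ref{scalars} thus give, for all large primes $r$,
$$\Trace(F^r\mid H^*(N(A_l)_g))=
\Trace(F^r\mid\fh)\,\Lambda_{\bL^r}^{\bG^r}(g,l).$$
The Frobenius eigenvalues on the cohomology with compact support of a variety
are algebraic integers \cite[XXI, 5.2.2]{SGA7}. By Lemmas \ref{c} and
\ref{acyclic}, so are the eigenvalues $\alpha$ of $F$ on $\fh$ and on
$H^*(N(A_l)_g)$. Infinitely many primes $r$ split completely in the number
field generated by these eigenvalues, and for such primes
$\alpha^r\equiv\alpha\pmod r$. With the congruence of Lemma \ref{scalars}, this
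shows that \eqref{goal} holds modulo infinitely many primes. Hence it holds.
\end{proof}

\section*{The formulae of Digne and Michel for all $q$}
In this section and the next one $\bG^1=\bG$, so that $\bZ=Z(\bL)^0$.
Intersection cohomology complexes are normalised to lie in degree $0$ on the
open stratum.

Let $\CE$ be a cuspidal Weil local system on an $F$-stable unipotent class $C$
of $\bL$. We recall the definition of its generalised Green function, see
\cite[\S\S3--4]{IC} and \cite[8.3]{CS}. The variety
$\{(g,x\bL)\mid x\inv gx\in\bZ'C\}$ is a finite covering of its image $D$ in
$\bG$, and $\CE$ defines a local system on this covering. Let $K$ be the
intersection cohomology extension to $\overline D$ of the direct image of this
local system. It inherits a Weil structure from $\CE$, and the generalised
Green function is the restriction of $\chi_K$ to the unipotent elements. For
large $q$, the following is \cite[Theorem 1.14]{GF}.

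\begin{proposition}\label{Lusztig}
Let $A=\IC(\overline C,\CE)$. For every $q$ and every unipotent $u\in\GF$ we
have $\chi_K(u)=R_\bL^\bG(\chi_A)(u)$.
\end{proposition}
\begin{proof}
Take $\Sigma=\overline C$. By \cite[Proposition 4.5]{IC}, the obvious
isomorphism over $D$ extends to an isomorphism $K\simeq\pr_{\bG!}K_\bU(A)$. The
complex $K_\bU(A)$ is supported on the closed set $S$ of pairs $(g,z)$ such
that the semisimple part of $g$ is conjugate to $z$. The map $S\to\bG$ is
finite, so its direct image functor is conservative and exact for the perverse
$t$-structure. Therefore $K_\bU(A)$ is a shifted perverse sheaf with no
subobject or quotient supported over $\bZ-\bZ'$. In other words it is the
intermediate extension of $K(A)$, and so it inherits a Weil structure.

The direct image of this structure agrees over $D$ with the structure of $K$,
hence is equal to it. The only point of $S$ above $u$ is $(u,1)$, so
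$\chi_K(u)=\chi_{K_\bU(A)}(u,1)$. The morphism of Lemma \ref{acyclic} is now an
isomorphism of Weil complexes, whence $\chi_{N(A)}(u)=c\,\chi_K(u)$. We
conclude by \eqref{chiN} and Theorem \ref{sheaves}.
\end{proof}

We use the notation of \cite{DLM} and \cite{DM}. Thus $\CI$ runs over the
$F$-stable blocks of the generalised Springer correspondence of $\bL$, with
cuspidal Levi subgroup $\bL_\CI$, and $\CI_\bG$ is the corresponding block of
$\bG$. The $Q^{\bL,\CI}_{wF}$, for $w$ in
$W_\bL(\bL_\CI)=N_\bL(\bL_\CI)/\bL_\CI$, are the generalised Green functions as
normalised in \cite[3.1]{DLM}. A local system $\iota$ of a block, with support
$C_\iota$, has characteristic function $\CY_\iota$, and
$c_\iota=\frac12(\operatorname{codim}C_\iota-\dim Z(\bL_\CI))$. The
$R_{\iota,\gamma}$ are defined in \cite[Lemma 6.9]{DLM}. Finally
$A(v)=C_\bL(v)/C_\bL(v)^0$.

\begin{corollary}\label{DM}
For any $q$ and any centre, and for unipotent $u\in\GF$ and $v\in\LF$, we have
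\begin{align*}
Q^\bG_\bL(u,v)&=|\LF|\inv\sum_\CI\sum_{w\in W_\bL(\bL_\CI)}
\frac{|Z^0(\bL_\CI)^{wF}|}{|W_\bL(\bL_\CI)|}
\overline{Q^{\bG,\CI_\bG}_{wF}(u)}\,Q_{wF}^{\bL,\CI}(v)\\
&=|v^\LF|\inv|A(v)|\inv\sum_\CI\sum_{\iota\in\CI_\bG^F,\,\gamma\in\CI^F}
\overline{\CY_\iota(u)}\,\CY_\gamma(v)R_{\iota,\gamma}q^{c_\iota-c_\gamma}.
\end{align*}
\end{corollary}
\begin{proof}
We follow \cite[Propositions 3 and 4]{DM}. By Proposition \ref{Lusztig}, the
functions $Q^{\bL,\CI}_{wF}$ and $Q^{\bG,\CI_\bG}_{wF}$ are Lusztig induced
from the same function; this is \cite[Proposition 3.2]{DLM}, now for all $q$.
So $R_\bL^\bG Q^{\bL,\CI}_{wF}=Q^{\bG,\CI_\bG}_{wF}$ by transitivity.

When $wF$ is taken up to conjugacy, the $Q^{\bL,\CI}_{wF}$ form an orthogonal
basis of the unipotently supported class functions, with squared norms
$|C_{W_\bL(\bL_\CI)}(wF)|/|Z^0(\bL_\CI)^{wF}|$; see
\cite[Corollary 3.5]{DLM}, and \cite{clean} for bad $p$. Expanding
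$\Lambda_\bL^\bG(u,-)$ in this basis gives the first formula. The second is
derived from the first in \cite{DM}, using only identities between generalised
Green functions which do not involve Lusztig induction.
\end{proof}

\section*{The conjectures of Malle and Rotilio}
For unipotent $u\in\GF$ and $v\in\LF$ we put
$$\tQ(u,v)=|v^\LF|\,Q_\bL^\bG(u,v)=\Lambda_\bL^\bG(u,v)/|C_\bL(v)^F|.$$
This is the value at $u$ of the Lusztig induction of the characteristic
function of the class $v^\LF$. Conjecture 2.3 of \cite{MR} asks that three
properties of $\tQ$, known for $F$-stable $\bP$, hold in general. They concern
its support, its values at regular $u$, and its integrality. The first two were
obtained in \cite{DM} under the assumptions recalled above, together with $q>2$
for the second. We write $\Ind_\bL^\bG$ for the induction of unipotent classes
of \cite{LS}.

\begin{proposition}\label{support}
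If $Q_\bL^\bG(u,v)\ne0$, then
$v^\bG\subseteq\overline{u^\bG}\subseteq\overline{\Ind_\bL^\bG(v^\bL)}$.
\end{proposition}
\begin{proof}
By Theorem \ref{main} the variety $\bY_{u,v}$ is not empty, so $u$ has a
conjugate in $v\bU$. We can now argue as in \cite[Proposition 2.2]{MR}. The
induced class meets $v^\bL\bU$ in a dense subset, which gives the second
inclusion. A cocharacter of $\bZ$ contracts $v\bU$ to $v$, which gives the
first.
\end{proof}

Let $C=v^\bL$. Let $\tilde C\to C$ be the equivariant \'etale covering with
group $A(v)$, whose points are those of $\bL/C_\bL(v)^0$. Let $\tilde A$ be the
direct image of its constant sheaf, extended by zero to $\Sigma=\overline C$.
By Lang's theorem $\chi_{\tilde A}$ is $|A(v)^F|$ times the characteristic
function of $v^\LF$, so Theorem \ref{sheaves} gives
\begin{equation}\label{cover}
|A(v)^F|\,\tQ(u,v)=\Trace(F\mid H^*_c(\tilde\CP_u)),
\end{equation}
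where $\tilde\CP_u$ is the $A(v)$-covering of
$\CP_u=\{x\bP\mid x\inv ux\in C\bU\}$ deduced from $\tilde C$.

\begin{proposition}\label{induced}
Let $C$ be an $F$-stable unipotent class of $\bL$ and let
$u\in\Ind_\bL^\bG(C)^F$. Then $\tQ(u,v)$ is a non-negative integer for every
$v\in C^F$. The sum of these integers over the $\LF$-classes in $C^F$ is the
number of fixed points of a permutation of the finite set $\CP_u$.
\end{proposition}
\begin{proof}
By \cite[Theorem 1.3]{LS}, induction preserves the codimension of classes, and
$\CP_u$ is a finite set on which $C_\bG(u)$ is transitive. In particular no
conjugate of $u$ lies in $(\overline C-C)\bU$, so $\CP_u$ is the whole fibre of
the proper map $\bO_\bU\to\bG\times\bZ$ at $(u,1)$. Hence, on a neighbourhood
of $(u,1)$, the complex $K_\bU(\tilde A)$ is the direct image of the constant
sheaf by a finite morphism, whose fibre at $(u,1)$ is $\tilde\CP_u$.

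On the other hand $K(\tilde A)=\nu_!\Ql$, where
$\nu\colon(\bG\times^\bL\tilde C)\times\bZ'\to\bG\times\bZ'$ commutes with $F$.
The morphism $\nu_!\Ql\to\nu_*\Ql$ is an isomorphism over the above
neighbourhood. So $H^0(N(\tilde A)_u)$ is the stalk of the sheaf of algebras
$R^0(j\nu)_*\Ql$, and $F$ acts on it by an algebra automorphism. By Lemma
\ref{acyclic} this algebra is the algebra of functions on $\tilde\CP_u$.

Thus the action of $F$ in \eqref{cover} comes from a permutation of
$\tilde\CP_u$, which commutes with the free action of $A(v)^F$. Its number of
fixed points is a multiple of $|A(v)^F|$, whence the first assertion. The same
argument for the trivial covering of $C$ gives the second.
\end{proof}

\begin{corollary}\label{one class}
\begin{enumerate}
\item Let $u$ be regular. Then $\tQ(u,-)$ is the characteristic function of a
single regular unipotent class of $\LF$.
\item Let $\bG$ be of type $A$, and let $C$ and $u$ be as in Proposition
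\ref{induced}. Then the restriction of $\tQ(u,-)$ to $C^F$ is the
characteristic function of a single $\LF$-class.
\end{enumerate}
\end{corollary}
\begin{proof}
In (1), Proposition \ref{support} shows that $\tQ(u,-)$ is supported on the
regular class $C$ of $\bL$. As $u$ lies in only one Borel subgroup, it lies in
only one conjugate of $\bP$, so $\CP_u$ is a point. In (2), $\CP_u$ is a point
because $C_\bG(u)=Z(\bG)C_\bG(u)^0$. In both cases Proposition \ref{induced}
gives non-negative integers with sum $1$.
\end{proof}

When the centre of $\bG$ is connected, the set $C^F$ in (2) is a single class
and we get $\tQ(u,v)=1$, which is \cite[Conjecture 2.9]{MR}. For an arbitrary
centre, (2) is the form this conjecture has to take.

We come to integrality. Under their assumptions, Digne and Michel showed that
$|A(v)|\tQ(u,v)$ is an integer \cite[Corollary 5]{DM}.

\begin{proposition}\label{integral}
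The denominator of $\tQ(u,v)$ is a power of $p$ which divides $|A(v)^F|$. If
$p$ is good for $\bL$, or if $p\ge5$, then $\tQ(u,v)$ is an integer.
\end{proposition}
\begin{proof}
A power of the action of $F$ in \eqref{cover} comes from a Frobenius
endomorphism of $\tilde\CP_u$. So the rational number $|A(v)^F|\tQ(u,v)$ is an
algebraic integer, hence an integer.

Let $\ell\ne p$ be any prime. That $\ell$ does not divide the denominator is an
instance of a divisibility property of Brou\'e \cite{Br}; here is a direct
argument. Let $F^n$ be a Frobenius endomorphism which stabilises $\bU$. For $m$
a positive multiple of $n$, the trace of $F^m(u,v)\inv$ on $H^*_c(\bX_\bU)$
counts the $e\in\bX_\bU$ such that $F^me=uev\inv$. The group $C_\bL(v)^F$ acts
freely on this set, so its order divides the trace. Now $F^n$ is an
automorphism of a $\mathbb Z_\ell$-lattice in $H^*_c(\bX_\bU,\mathbb Q_\ell)$.
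By the Cayley-Hamilton theorem, the identity is a $\mathbb Z_\ell$-linear
combination of its positive powers. Hence $\tQ(u,v)\in\mathbb Z_\ell$. As
$\Lambda_\bL^\bG$ does not depend on $\ell$, the first assertion follows.

If $p$ is good for $\bL$, every unipotent element of $C_\bL(v)$ lies in
$C_\bL(v)^0$ by \cite[III, 3.15]{SS}, so $p$ does not divide $|A(v)|$. If
$p\ge5$, it can be bad only for the components of $\bL$ of type $E_8$. Their
product $\bG_1$ is a direct factor: we have $F$-stable decompositions
$\bG=\bG_1\times\bG_2$ and $\bL=\bG_1\times\bL_2$, and $p$ is good for $\bL_2$.
Each value of $\tQ$ is then $0$ or a value of $\tilde Q_{\bL_2}^{\bG_2}$.
\end{proof}

The integrality conjecture thus remains open only when $p\in\{2,3\}$ divides
$|A(v)^F|$ and $u$ is not in the class induced from $v^\bL$. We have not been
able to settle this case.

\section*{The Mackey formula on a coset}
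The last section of \cite{DM} was motivated by a case of the Mackey formula
left open in \cite{BM}. For connected groups this formula is now a theorem of
Cotner \cite{Co}, who uses \cite{GRV} to reduce it to the case of large $q$
treated in \cite{Bo}. For disconnected groups, cases of it are proved in
\cite{DM94} and \cite{Ci}. The lemmas above give it on any coset, without using
these results.

We return to an arbitrary $\bG^1$. Let $\bM^1$ be a second coset like $\bL^1$,
attached to a parabolic subgroup with Levi subgroup $\bM$. Let $\CS$ be the set
of $x\in\bG$ such that $\bL\cap\lexp x\bM$ contains a maximal torus of $\bG$
and $\bL^1\cap\lexp x\bM^1$ is not empty. For $x\in\CS$ this last set is a
coset of $\bL\cap\lexp x\bM$, and it is the one understood below.

\begin{theorem}\label{Mackey}
As maps from functions on $\bM^{1F}$ to functions on $\bL^{1F}$, we have
$$\lexp*R_\bL^\bG\circ R_\bM^\bG=\sum_{x\in\LF\backslash\CS^F/\bM^F}
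R^\bL_{\bL\cap\lexp x\bM}\circ\lexp*R^{\lexp x\bM}_{\bL\cap\lexp x\bM}
\circ\ad x.$$
\end{theorem}
\begin{proof}
In terms of kernels, we have to show for $l\in\bL^{1F}$ and $m\in\bM^{1F}$ that
\begin{multline}\label{kernels}
\frac1{|\GF|}\sum_{g\in\bG^{1F}}\Lambda_\bL^\bG(g,l)\Lambda_\bM^\bG(g,m)=\\
\frac1{|\LF||\bM^F|}\sum_{x\in\CS^F}\ \sum_{k\in(\bL^1\cap\lexp x\bM^1)^F}
\Lambda^\bL_{\bL\cap\lexp x\bM}(l,k)\,
\Lambda^{\lexp x\bM}_{\bL\cap\lexp x\bM}(\lexp xm,k).
\end{multline}

Assume first that $l$ is $\bG$-regular. By \eqref{regular} the left-hand side
is $\Lambda_\bM^\bG(l,m)$. In a non-zero term on the right, the semisimple
parts of $k$ and $l$ are $\bL$-conjugate, so $k$ is $\lexp x\bM$-regular. By
\eqref{regular} again, the right-hand side is
$$|\LF|\inv\sum_{\{x\in\CS^F\mid\lexp xm\in\bL^1\}}
\Lambda^\bL_{\bL\cap\lexp x\bM}(l,\lexp xm).$$
Let $l=su$ and $m=tv$ be the Jordan decompositions, and let
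$\bH=C_\bG(s)^0=C_\bL(s)^0$. By Proposition \ref{char}, each side is now
$|\bH^F|\inv\sum_y\Lambda^\bH_{\bH\cap\lexp y\bM}(u,\lexp yv)$. On the left,
$y$ runs over the elements of $\GF$ such that $\lexp yt=s$. On the right, $y$
must also satisfy $y\in\CS$ and $\lexp ym\in\bL^1$.

These two extra conditions hold for every non-zero term. Indeed, for such a
term $\lexp yv\in\bH u$, so $\lexp ym\in\bH l\subset\bL^1$. Further, the torus
$\lexp y(C_\bM(\bM^1)^0)$ centralises $s$, so it lies in $\bH$, and hence in a
maximal torus of $\bL$. This maximal torus is contained in its centraliser
$\lexp y\bM$. This proves \eqref{kernels} for $\bG$-regular $l$.

Assume next that \eqref{large} holds for $l$. Apply both sides of the theorem
to a function of type $(\bT,\theta)$ and evaluate at $zl$, for $z\in\bZ^F$. We
get two functions of $z$ in the span of $\Theta(\bT,\theta)$. For the left-hand
side this is Lemma \ref{types}. For the right-hand side it follows from the
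same lemma and from the equality
$\Lambda^\bL_{\bL\cap\lexp x\bM}(zl,zk)=\Lambda^\bL_{\bL\cap\lexp x\bM}(l,k)$.
By the first case the two functions agree on $\bZ'^F$, so they agree at $1$.

Consider finally the general case. By Lemma \ref{scalars}, equality
\eqref{kernels} holds for $(\bG^r,F_r)$ at the diagonal elements $l$ and $m$,
for every large prime $r$. Clear the denominators. The summands are integers
which are invariant under $\sigma$, so modulo $r$ only those with diagonal
indices remain. By Lemma \ref{scalars} these are congruent to the summands for
$\bG$. Counting fixed points of $\sigma$ shows that the group orders are also
congruent to those for $\bG$. So \eqref{kernels} holds modulo all large primes,
and therefore it holds.
\end{proof}

\end{document}
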